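# Nontriviality of special cycles on unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a version of Mazur's conjecture on Heegner points in every odd dimension. The cycles are the translates of a $U(n-1,1)$ Shimura subvariety in a compact $U(2n-1,1)$ Shimura variety. Take an ordinary automorphic representation with root number $-1$ and large residual image. After one auxiliary twist, the $p$-adic Abel–Jacobi classes of these cycles are nonzero for all but finitely many characters of an anticyclotomic $\mathbb Z_p$-extension, and the corresponding Selmer groups have dimension one. No nonvanishing of an $L$-function is assumed. The conditions on the base field hold, for example, for every real quadratic field.

## 1 Introduction

Mazur conjectured that Heegner points remain nontrivial along an anticyclotomic $\mathbb Z_p$-tower, and Cornut and Vatsal proved it [Co1, Va]. Many families of higher dimensional special cycles are now known to satisfy similar distribution relations [Co2, GS, Lo, Zh, CFL]. Their arithmetic consequences all require the family to be nonzero, and Zhao singles this out as the main difficulty [Zh, §5.3.2].

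We prove nontriviality for the translates of $U(n-1,1)$ in $U(2n-1,1)$. These subvarieties underlie the last example of [Zh, §5.2], the Euler system of [GS], and the arithmetic theta lifts of [LL].

Let $F\ne\mathbb Q$ be totally real and let $E/F$ be a CM extension. Let $\Pi$ be a conjugate self-dual cuspidal representation of $GL_{2n}(\mathbb A_E)$, cohomological for trivial coefficients. Fix an odd prime $p$ and an isomorphism $\overline{\mathbb Q}_p\simeq\mathbb C$. Let $\rho$ be the Galois representation of $\Pi$, normalized so that $\rho^c\simeq\rho^\vee(1)$. Our conditions are as follows.

**(A)** The root number of $\Pi$ is $-1$, and $\Pi$ is a base change from a totally definite unitary group. The second requirement is automatic if $n[F:\mathbb Q]$ is even.

**(B)** The prime $p$ splits completely in $E$, the representation $\Pi$ is unramified and ordinary above $p$, and Leopoldt's conjecture holds for $(F,p)$. The last requirement is Brumer's theorem if $F/\mathbb Q$ is abelian.

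**(C)** Let $E^{\rm solv}$ be the maximal solvable extension of $E$. On $\mathrm{Gal}(\overline E/E^{\rm solv})$ the residual representation $\bar\rho$ is absolutely irreducible, and some element of this group has a one-dimensional fixed space.

The local root numbers of $\Pi$ determine a hermitian space $V$ of signature $(2n-1,1)$ at one real place and definite at the others. Let $\pi_f$ be a descent of $\Pi$ to $G=U(V)$. A subspace $W$ of signature $(n-1,1)$ gives cycles $Z_K(g)$ of codimension $n$ on the Shimura variety of $G$. We write $z_\chi(g)$ for the $\chi$-part of such a cycle, and $AJ_u$ for the Abel–Jacobi map attached to a vector $u\in\pi_f^K$. Let $\Gamma\simeq\mathbb Z_p$ be the Galois group of the anticyclotomic tower at a place $\mathfrak p\mid p$ of $F$. Section 2.1 gives the precise definitions.

**Theorem 1.1 (nontriviality).** *Assume (A), (B) and (C). There are a ring class character $\chi_0$, a subspace $W$, a level $K$, a vector $u\in\pi_f^K$ and an element $t\in G(F_{\mathfrak p})$ with the following property. For all but finitely many finite order characters $\chi$ such that $\chi/\chi_0$ factors through $\Gamma$:*

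1. *$AJ_u(z_\chi(t^r))\neq0$ for all large $r$, even after localization at a place above $\mathfrak p$;*
2. *$\dim H^1_f(E,\rho\otimes\chi)=1$.*

The theorem applies to every odd symmetric power of an elliptic curve with a prime of multiplicative reduction (§6.2). Any $\chi_0$ that is trivial at the nonsplit places and kills one explicit Selmer group will do (Theorem 6.1).

Earlier results in arbitrary rank begin with a nonzero $L$-value. Li–Liu [LL] and Disegni–Liu [DL] obtain nonzero cycles from the derivative of a complex or a $p$-adic $L$-function. The reciprocity laws of [LTXZZ] and [Cz] pass from a central value to a cycle for a congruent representation. I know of no earlier theorem that gives a nonzero class for a prescribed $\Pi$ with large image and $n\ge2$ without such a hypothesis.

The equidistribution argument of Cornut and Vatsal does not carry over. The Galois group only permutes connected components, and each component is already an average over $SU(n)$, which might vanish. Our proof has four steps instead.

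- The cycles are values of one Iwasawa class. We evaluate this class at a character of infinite order and find an automorphic period. For $n=1$ this is the strategy of [BDP, CH]; see [LZ] for $GSp_4$. Our computation combines Cayley's identity for $\det(\partial)$ with the geometric Sen theory of Pan and Rodríguez Camargo [Pa, RC1, RC2].
- The Rallis inner product formula shows that some such period is nonzero if a central $L$-value is nonzero.
- That value is nonzero if a Selmer group vanishes. This is Ribet's method, as developed by Bellaïche–Chenevier, Skinner–Urban and Wan [BC, SU, Wa]. We need a singular weight, and we give a proof that uses a theta lift.
- We make the Selmer group vanish by twisting, following Mazur and Rubin [MR2].

Section 2 fixes the global and local setting and constructs the Iwasawa class. Sections 3 and 4 treat the reciprocity law and the periods, first locally or abstractly and then globally. Section 5 is about Selmer groups. Section 6 proves Theorem 1.1 and gives examples.

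## 2 General setup

### 2.1 Global setting

Put $m=n-1$ and $d=2n-1$. Coefficients lie in a finite extension $\Phi/\mathbb Q_p$ with ring of integers $\mathcal O$, enlarged when convenient. The cyclotomic character $\epsilon$ has Hodge–Tate weight $1$.

We use the endoscopic classification for unitary groups and generic parameters [KMSW, CZ], whose remaining inputs are supplied by [AGIKMS, HD]. We also use that regular algebraic conjugate self-dual cuspidal representations are tempered, and that their Galois representations are pure and satisfy local-global compatibility [Ca].

**Theta lifts.** These are taken with trivial splitting characters. Let $\sigma$ be a tempered representation of the unitary group of a hermitian space of dimension $2n$.

**(T1)** Locally, $\sigma$ lifts to exactly one skew-hermitian space of dimension $2n$. The product of the signs of the two spaces is the local root number of $\sigma$. See [GI], and [KV] for compact real groups.

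**(T2)** Let $\sigma$ be cuspidal. Let $U$ be skew-hermitian of dimension $2n+2s$ with $s\in\{0,1\}$, and suppose that the lifts to the smaller spaces of its Witt tower vanish. Then the lift to $U$ is cuspidal, and for large $S$
$$\|\theta(\phi,\varphi)\|^2=c\,L^S(s+\tfrac12,\sigma)\prod_{v\in S}Z_v,\qquad Z_v=\int\langle g\phi_v,\phi_v\rangle\langle g\varphi_v,\varphi_v\rangle\,dg,$$
with $c\neq0$. The integrals converge absolutely. At a finite place, $Z_v$ is not identically zero exactly when the local lift is nonzero [GQT]. The same is clear when the group is compact.

Global lifts to dimension less than $2n$ always vanish, because $\sigma$ is tempered at an unramified split place.

**The Shimura variety.** By (T1), at each finite place there is one hermitian space $V_v$ on which representations with base change $\Pi_v$ exist and lift to $U(n,n)$. Together with definite spaces at infinity, these form an incoherent collection, because the root number is $-1$. So after choosing a real place they come from a space $V$ as in the introduction.

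Let $X_K$ be the Shimura variety of $G=U(V)$. It is projective of dimension $d$ over $E$. Of the two embeddings $\tau:E\to\mathbb C$ above the chosen place, take the one for which the holomorphic tangent space at a negative line $\ell\subset V\otimes_\tau\mathbb C$ is $\mathrm{Hom}(\ell^\perp,\ell)$. It determines places $w\mid\mathfrak p\mid p$ of $E$ and $F$, and $G(F_{\mathfrak p})=GL(V_w)$.

Fix $\pi_f$ with base change $\Pi_f$. Every discrete series with trivial infinitesimal character completes $\pi_f$ to an automorphic representation, and the Hecke eigenvalues of $\Pi$ occur only in degree $d$. Put
$$\mathsf M=\mathrm{Hom}_{G(\mathbb A_f)}\bigl(\pi_f,\varinjlim H^d(X_{K,\overline E},\Phi)\bigr),\qquad \mathsf V=\mathsf M^\vee(-m).$$
The Hochschild–Serre spectral sequence, localized at these eigenvalues, gives a canonical equivariant map
$$\eta:\pi_f\longrightarrow\varinjlim H^d(X_K,\mathsf M^\vee)$$
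into continuous étale cohomology.

For $u\in\pi_f^K$ and an $m$-dimensional cycle $z$ defined over $E'$, put $AJ_u(z)=\int_z\eta(u)\in H^1(E',\mathsf V)$. By the projection formula, this is the usual Abel–Jacobi class of the corresponding Hecke component of $z$, pushed along the map $H^d(X_{K,\overline E},\Phi(n))\to\mathsf V$ dual to $u$.

**Characters.** Let $\mathbf T=U(1)$ and $[\mathbf T]=\mathbf T(F)\backslash\mathbf T(\mathbb A_f)$. Let $\Gamma\simeq\mathbb Z_p$ be the largest torsion-free quotient of $[\mathbf T]$ that is unramified outside $\mathfrak p$. Call a finite order character of $[\mathbf T]$ *admissible* if it is trivial at every nonsplit place.

For admissible $\chi_0$, let $\mathfrak X$ be the set of continuous $p$-adic characters $\chi$ such that $\chi/\chi_0$ factors through $\Gamma$. Through $z\mapsto z/\bar z$ and class field theory, each gives a twist $\rho_\chi=\rho\otimes\chi$.

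Call $\psi\in\mathfrak X$ an *edge character* if $\psi(x)=x^{-1}$ near $1$ in $\mathbf T(F_{\mathfrak p})=E_w^\times$. There are infinitely many. Each comes from an automorphic character $\psi^{\mathbb C}$ with component $x\psi(x)$ at $\mathfrak p$ and $\tau^{-1}$ at infinity.

Finite order characters and edge characters are called *algebraic*. For these, let $\Pi_\chi$ be the twist of $\Pi$ attached to $\rho_\chi$. If $\chi\in\mathfrak X$ has finite order, the local root numbers do not change, so
$$L(\tfrac12,\Pi_\chi)=0. \tag{2.1}$$

**Cycles.** Let $V=W\oplus W'$ be an orthogonal decomposition with $W'$ totally positive of dimension $n$. Let $H=U(W)$, and let $Z$ be its Shimura variety. The geometric components of $Z$ are indexed, through $\det$, by a quotient of $[\mathbf T]$. Let $Z_K(g)$ be the image in $X_K$ of the neutral component translated by $g$. For $\chi$ of finite order put
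$$z_\chi(g)=\sum_h\chi(\det h)\,Z_K(hg),$$
where $h$ runs over the components of $Z$ at a small level.

By the reciprocity law for components, the local system $\mathcal L_\chi$ on $Z$ attached to $\chi\circ\det$ is the pullback of a Galois character $\underline\chi$. So for every $\chi\in\mathfrak X$ we have a trace map
$$\int_Z\chi:\ H^d(Z,\mathcal L_\chi\otimes\mathsf M^\vee)\longrightarrow H^1(E,\mathsf V\otimes\underline\chi),$$
which we normalize to be independent of the level. Then $AJ_u(z_\chi(g))$ is a nonzero multiple of $\int_Z\chi\,\eta(gu)$.

### 2.2 Local setting

Choose bases of $W_w$ and $W'_w$. The graphs of maps $y:W'_w\to W_w$ form a chart $M_n(\mathbb Q_p)$ of the Grassmannian of $n$-planes in $V_w$. On this chart $H(F_{\mathfrak p})=GL_n(\mathbb Q_p)$ acts by left multiplication, and $\mathrm{Hom}(W'_w,W_w)$ acts by translation.

Put $\Omega_r=1+p^rM_n(\mathbb Z_p)$ and $\Omega=\Omega_1$. Let $J_r\subset GL_{2n}(\mathbb Z_p)$ be the stabilizer of $\Omega_r$, and put $J=J_1$. Let $t$ be the conjugate of $\mathrm{diag}(p\cdot1_n,1_n)$ that acts by $y\mapsto1+p(y-1)$.

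Ordinarity means that $\pi_{\mathfrak p}$ is the unnormalized induction of an unramified character of a Borel subgroup with $p$-adic unit values. By induction in stages, $\pi_{\mathfrak p}$ is the space of smooth sections of an equivariant bundle on the Grassmannian.

For a locally constant function $a$ on $\Omega$, let $u_a\in\pi_{\mathfrak p}$ be $a$ times the spherical section. The map $a\mapsto u_a$ is $J$-equivariant. Write $u_r$ for the vector attached to the indicator function of $\Omega_r$. The element $t$ acts on the fibre at $y=1$ by a $p$-adic unit $\alpha$, so
$$t\,u_r=\alpha\,u_{r+1}. \tag{2.2}$$

### 2.3 The Iwasawa class

The following is the usual construction of a norm compatible family, as in [Lo] and [Zh, §4], written with measures. Fix a vector $u^{\mathfrak p}$ away from $\mathfrak p$ and a sufficiently small level $K=K^{\mathfrak p}J$. Put $u=u_1\otimes u^{\mathfrak p}$. Let $\mathcal D$ be the $J$-module of $\mathcal O$-valued measures on $\Omega$.

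**Lemma 2.1 (interpolation).** *There is a class $\tilde\eta\in H^d(X_{K,E_w},\mathcal D\otimes\mathsf M^\vee)$ whose value on each locally constant function $a$ is $\eta(u_a\otimes u^{\mathfrak p})$.*

*Proof.* Choose a lattice in $\mathsf M^\vee$ for which $\eta(u)$ is integral. By (2.2), the classes $\eta(u_r\otimes u^{\mathfrak p})$ are integral at level $K^{\mathfrak p}J_r$. They are compatible under traces. The torsion subgroups are finite, so these classes lift to a compatible system of integral classes. Now apply Shapiro's lemma. ∎

For $\chi\in\mathfrak X$ put $f_\chi(y)=\chi(\det y)$ on $\Omega$. This is an eigenfunction of $H\cap K$ with character $\chi^{-1}\circ\det$. Define
$$\kappa(\chi)=\int_Z\chi\,\tilde\eta(f_\chi)\in H^1(E_w,\mathsf V\otimes\underline\chi).$$
The same formula with the universal character gives a class $\kappa$ in a finitely generated module over $\Lambda=\mathcal O[[\Gamma]][1/p]$, and $\kappa(\chi)$ is its specialization.

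If $\chi$ has finite order and $r$ is large, (2.2) gives
$$u_{f_\chi}=\alpha^{-r}\sum_{j\in\Omega/\Omega_{r+1}}\chi(\det j)\,j\,t^ru_1.$$
Here $j\in H(F_{\mathfrak p})$. Therefore
$$\kappa(\chi)\text{ is a nonzero multiple of the localization of }AJ_u(z_\chi(t^r)). \tag{2.3}$$

## 3 Reciprocity law

### 3.1 Abstract relation

Let $\mathfrak g$ and $\mathfrak h$ be the Lie algebras of $G(F\otimes\mathbb Q_p)$ and $H(F\otimes\mathbb Q_p)$. Let $\delta$ be the character of $\mathfrak h$ given by the trace on $W_w$.

Let $\partial_{ij}$ be the matrix units of the abelian subalgebra $\mathrm{Hom}(W'_w,W_w)$. Put
$$\Delta=\det(\partial_{ij})\in U(\mathfrak g),$$
and let $\Delta_{ij}$ be the cofactors. Since $\Delta$ is an eigenvector of $\mathfrak h$ with character $\delta$, each $\mathfrak g$-module $A$ gives a complex of $\mathfrak h$-modules
$$\mathsf C(A)=[\delta\otimes A\xrightarrow{\ \Delta\ }A]$$
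in degrees $-1$ and $0$. This functor is exact.

Suppose that $\mathrm{res}:A\to B$ is $\mathfrak h$-linear and $\mathrm{res}\circ\Delta=0$. It then extends to a map $\mathsf C(A)\to B$. So a class $\beta\in\mathrm{Ext}^i_{\mathfrak g}(M,A)$ induces a morphism $\mathsf C(M)\to B[i]$. For the trivial module we have $\mathsf C(1)=\delta[1]\oplus1$. The first summand gives a secondary operation
$$\mathfrak s:\mathrm{Ext}^i_{\mathfrak g}(1,A)\longrightarrow\mathrm{Ext}^{i-1}_{\mathfrak h}(\delta,B).$$
On cochains it is given, up to sign, by
$$\mathfrak s(\phi)(y_1,\dots,y_{i-1})=\frac1n\sum_{j,k}\mathrm{res}\bigl(\Delta_{jk}\,\phi(\partial_{jk},y_1,\dots,y_{i-1})\bigr). \tag{3.1}$$
Indeed, in the standard resolution $U(\mathfrak g)\otimes\wedge^\bullet\mathfrak g$, the element $\frac1n\sum\Delta_{jk}\otimes\partial_{jk}$ is an eigenvector of $\mathfrak h$ with boundary $\Delta$. Wedging with it is therefore a null-homotopy of $y\mapsto\Delta\otimes y$ on the standard resolution for $\mathfrak h$.

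Let $\mathcal M$ be the $\mathfrak g$-module of locally analytic functions on $\Omega$. If $a\in\mathcal M$ is locally constant, then $a$ is killed by $\mathfrak g$, and $a\det^{-1}$ is an eigenvector of $\mathfrak h$ with character $\delta$.

**Theorem 3.1 (abstract relation).** *For $\beta\in\mathrm{Ext}^i_{\mathfrak g}(\mathcal M,A)$ and locally constant $a$, we have*
$$\mathrm{res}\,\beta(a\,{\det}^{-1})=\pm\frac1{(n-1)!}\,[\delta]\cup\mathfrak s(\beta(a))\quad\text{in }\mathrm{Ext}^i_{\mathfrak h}(\delta,B),$$
*where $[\delta]\in\mathrm{Ext}^1_{\mathfrak h}(1,1)$ is the class of $\delta$.*

*Proof.* Cayley's identity says that
$$\Delta({\det}^s)=\pm s(s+1)\cdots(s+n-1)\,{\det}^{s-1}.$$
Put $b=a\log\det$ and $f=a\det^{-1}$. Differentiating at $s=0$ gives $\Delta b=\pm(n-1)!\,f$. So $\mathsf C(\mathcal M)$ contains the subcomplex $[\delta\otimes\langle a,b\rangle\to\langle f\rangle]$, whose differential is onto with kernel $\delta\otimes a$.

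In the derived category, the inclusion of $\langle f\rangle$ therefore factors through $(\delta\otimes a)[1]$, by way of the class of the extension $\delta\otimes\langle a,b\rangle$. Since $yb=-\delta(y)a$ for $y\in\mathfrak h$, this class is $\pm[\delta]/(n-1)!$. Compose with $\mathsf C(\mathcal M)\to B[i]$. ∎

The same proof works for sheaves of modules that are equivariant under an abstract group.

Let $\ell\subset W_w$ be the line of the first basis vector. The algebra $\mathfrak n=\mathrm{Hom}(V_w/\ell,\ell)$ has a basis $\partial_{11},\dots,\partial_{1n},e_2,\dots,e_n$ with $e_i\in\mathfrak h$. The bracket $[e_i,\partial_{jk}]$ is $\partial_{1k}$ if $i=j$, and zero otherwise.

**Lemma 3.2 (evaluation).** *Let $\mathrm{ev}$ be a linear form on $A$ that vanishes on $\mathfrak nA$. Then $\mathrm{ev}\circ\Delta=0$, and every $n$-cocycle $\phi$ of $\mathfrak g$ with values in $A$ satisfies*
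$$\mathrm{ev}\sum_{j,k}\Delta_{jk}\,\phi(\partial_{jk},e_2,\dots,e_n)=\pm\, n!\ \mathrm{ev}\,\phi(\partial_{11},\dots,\partial_{1n}).$$

*Proof.* The commutation relations show that $\mathrm{ev}(D\mathfrak nA)=0$ for every polynomial $D$ in the $\partial_{jk}$. Expanding along the first row gives $\mathrm{ev}\circ\Delta=0$. It also shows that only the terms with $j=1$ contribute to the sum. For $1\le k\le n$ put
$$c_k=\sum_{\gamma\in S_n}\mathrm{sgn}(\gamma)\ \mathrm{ev}\Bigl(\prod_{i>k}\partial_{i\gamma(i)}\ \phi(\partial_{1\gamma(1)},\dots,\partial_{1\gamma(k)},e_{k+1},\dots,e_n)\Bigr).$$
The two sides of the lemma are $c_1$ and $\pm c_n$.

Write the cocycle identity for the $n+1$ elements
$$\partial_{1\gamma(1)},\dots,\partial_{1\gamma(k)},\ \partial_{k+1,\gamma(k+1)},\ e_{k+1},\dots,e_n.$$
Apply $\prod_{i>k+1}\partial_{i\gamma(i)}$ and then $\mathrm{ev}$. Only two terms survive: the action of $\partial_{k+1,\gamma(k+1)}$, and its bracket with $e_{k+1}$. Summing over $\gamma$ gives $c_k=\pm c_{k+1}$. ∎

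A change of basis of $W_w$ multiplies $\Delta$ and $\mathfrak s$ by a nonzero scalar. So the lemma applies to any line in $W_w\otimes\mathbb C_p$.

### 3.2 Realization

Work over a finite extension $k$ of $E_w$ that contains $\Phi$, and put $C=\mathbb C_p$. Let $X_\infty\to X_{K,C}$ be the tower with group $K_p$. Let $\mathcal C$ be the pro-étale sheaf attached to $C^{\rm la}(K_p)\widehat\otimes\widehat{\mathcal O}$, and let $\nu$ be the projection to the analytic site.

The sheaf $\mathcal A=\nu_*\mathcal C$ consists of the locally analytic functions on $X_\infty$, and it is a sheaf of $\mathfrak g$-modules. Let $\mathcal B$ be the same sheaf for $Z$. We use the following results of [RC1, RC2], for $X$ and also for $Z$.

**(S1)** We have $R^i\nu_*\mathcal C=0$ for $i>0$.

**(S2)** The Hodge–Tate period of $z\in X_\infty(C)$ is a line $\ell\subset V_w\otimes C$. The geometric Sen morphism identifies the Tate-twisted tangent space at $z$ with $\mathfrak n_z=\mathrm{Hom}((V_w\otimes C)/\ell,\ell)$. Evaluation at $z$ vanishes on $\mathfrak n_z\mathcal A$.

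We record three consequences.

First, by (S1) and the Poincaré lemma for locally analytic functions, the complex $C^\bullet(\mathfrak g,\mathcal A)$ is the limit over levels of $R\nu_*\widehat{\mathcal O}$. Its cohomology sheaves are $\Omega^i(-i)$, and its hypercohomology is étale cohomology tensored with $C$ [Sc]. Likewise, for an edge character $\psi$,
$$\mathrm{Ext}^i_{\mathfrak h}(\delta,\mathcal B)=\varinjlim H^i(Z_C,\mathcal L_\psi)\otimes C. \tag{3.2}$$

Second, restrict local $i$-cocycles to $\mathfrak n_z$ and evaluate them at $z$. This gives a surjection onto $\wedge^i\mathfrak n_z^\vee$. By cup products it is enough to treat $i=1$. A section of $\Omega^1(-1)$ classifies a self-extension $\mathcal E$ of $\widehat{\mathcal O}$, and is the Sen operator of $\mathcal E$. The associated cocycle is the derivative of a lift of $1$ to $\nu_*(\mathcal E\otimes\mathcal C)$. The Sen operator of $\mathcal E\otimes\mathcal C$ kills this lift. So by (S2) and the Leibniz rule, the cocycle restricted to $\mathfrak n_z$ is the given section, up to sign.

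Third, if $z$ comes from $Z_\infty$ then $\ell\subset W_w\otimes C$. By Lemma 3.2, the restriction map $\mathrm{res}:\mathcal A\to\mathcal B$ satisfies $\mathrm{res}\circ\Delta=0$. So §3.1 applies.

Choose a nonzero Galois invariant $\omega\in\mathsf M\otimes C(n)$. By the Hodge–Tate decomposition, it is an embedding of $\pi_f$ into $\varinjlim H^m(X_K,\Omega^n)$. It corresponds to an automorphic representation $\pi=\pi_\infty\otimes\pi_f$, where $\pi_\infty$ is the discrete series of Hodge type $(n,m)$.

At a point of the symmetric domain of $H$, write the holomorphic tangent space of $X$ as $\mathcal T\oplus\mathcal N$, tangent and normal to $Z$. The cohomology class of $\pi_\infty$ sends $\det\mathcal N\otimes\det\overline{\mathcal T}$ onto a highest weight line $\mathbb Cv_0$ of the minimal $K_\infty$-type. The stabilizer of the point in $H$ acts on $v_0$ by $\tau\circ\det$.

**Theorem 3.3 (reciprocity law).** *Let $\psi$ be an edge character. Put $a(y)=\psi^{\mathbb C}_{\mathfrak p}(\det y)$ and $\varphi=v_0\otimes u_a\otimes u^{\mathfrak p}\in\pi$. If*
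$$\int_{H(F)\backslash H(\mathbb A)}\varphi(h)\,\psi^{\mathbb C}(\det h)\,dh\ne0,$$
*then $\kappa(\psi)\neq0$.*

*Proof.* **Step 1: applying the abstract relation.** Send $\mu\in\mathcal D$ and $f\in\mathcal M$ to the locally analytic function $g\mapsto\mu(gf)$ on $K_p$. This defines a map of pro-étale sheaves $\mathcal D\to\mathcal Hom_{\mathfrak g}(\mathcal M,\mathcal C)$. Apply it to $\tilde\eta$, use (S1), and contract with $\omega$. We get a class
$$\beta\in\mathrm{Ext}^d_{\mathfrak g}(\mathcal M,\mathcal A(n)),$$
computed among sheaves that are equivariant for the abstract group $G_k$.

The function $\log(\psi\circ\det)$ on $Z_\infty$ is a section of $\mathcal B$. Its derivative under $\mathfrak h$ is $-\delta$, and its Galois coboundary is $\pm\log\underline\psi$. So $[\delta]=\pm\log\underline\psi$ in the equivariant group $\mathrm{Ext}^1_{\mathfrak h}(1,\mathcal B)$. Since $f_\psi=a\det^{-1}$, Theorem 3.1 gives
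$$\mathrm{res}\,\beta(f_\psi)=\pm\tfrac1{(n-1)!}\,\log\underline\psi\cup\mathfrak s(\beta(a)).$$
The groups (3.2) vanish above degree $2m$. So the trace map gives
$$\langle\kappa(\psi),\omega\rangle=\pm\tfrac1{(n-1)!}\,I\cdot\log\underline\psi\quad\text{in }H^1(G_k,\underline\psi(1)\otimes C),\qquad I=\int_Z\psi\,\mathfrak s(\beta(a)).$$

The element $I\in\underline\psi(1)\otimes C$ is Galois invariant, and it can be computed over $C$. Suppose $I\ne0$. Then $\underline\psi$ has Hodge–Tate weight $-1$, so $\log\underline\psi$ is not a coboundary in $C$, by Tate's theorem. Hence $\kappa(\psi)\ne0$. It remains to identify $I$ with the period.

**Step 2: a map of vector bundles.** Formula (3.1) is linear over functions of finite level. On cohomology sheaves in degree $n$ it gives, omitting Tate twists, a map
$$s:\Omega^n_X|_Z\longrightarrow\Omega^m_Z\otimes\mathcal L_{\det^{-1}}\simeq\det\mathcal N^\vee.$$
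This map is equivariant for $H(\mathbb A_f)$. It is nonzero, by Lemma 3.2 and the surjection onto $\wedge^n\mathfrak n_z^\vee$.

The source is $\bigoplus_i\Omega_Z^i\otimes\wedge^{n-i}\mathcal N^\vee$, so the $i$-th component of $s$ is a section of $\wedge^i\mathcal T\otimes\wedge^i\mathcal N^\vee$. The tangent bundle $\mathcal T$ of the compact ball quotient $Z$ is Hermite–Einstein. The bundle $\mathcal N^\vee$ is a sum of $n$ copies of a line bundle of degree $\frac1n\deg K_Z$. For $1\le i\le m$, the bundle $\wedge^i\mathcal T\otimes\wedge^i\mathcal N^\vee$ is therefore semistable of slope
$$i\bigl(\tfrac1n-\tfrac1m\bigr)\deg K_Z<0,$$
and it has no sections. Thus $s$ is a locally constant multiple of the projection onto $\det\mathcal N^\vee$. By equivariance, this multiple is a nonzero constant.

**Step 3: the period.** Over $C$, the class $\beta(a)$ is $\omega(u_a\otimes u^{\mathfrak p})$. It comes from $\tau_{\le n}R\nu_*\widehat{\mathcal O}$, and its image in $H^m(X,\Omega^n)$ is the given coherent class. The complex for $Z$ has no cohomology sheaves above degree $m$. So $\mathfrak s(\beta(a))$ is obtained by applying $s$ to this coherent class.

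By Step 2, $I$ is a nonzero multiple of the integral over $Z$, weighted by $\psi^{\mathbb C}$, of the $\det\mathcal N\otimes\det\overline{\mathcal T}$ component of the harmonic representative. This component is $\varphi$. ∎

## 4 Periods and central values

Fix an edge character $\psi$, and put $\pi'=\pi\otimes(\psi^{\mathbb C}\circ\det)$. Let $\Sigma$ consist of $\mathfrak p$ and the real places. For $v\in\Sigma$ choose a local decomposition $V_v=W_v\oplus W'_v$ as above. Let $\varphi_v\in\pi'_v$ be the vector of Theorem 3.3: it is $u_a$ at $\mathfrak p$, it is $v_0$ at $\tau$, and it spans the trivial representation at the other real places.

### 4.1 Local test functions

**Lemma 4.1 (test function).** *For $v\in\Sigma$ there is $\phi_v\in C_c^\infty(V_v^n)$ such that $Z_v(\phi_v,\varphi_v)\neq0$ and the following holds. For each $x$ in the support of $\phi_v$ there is $g_x\in G_v$ with $g_xW_v=x^\perp$, and for every continuous $U(x^\perp)$-invariant form $P$ on $\pi'_v$,*
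$$\int_{U(x^\perp)\backslash G_v}\phi_v(g^{-1}x)P(g\varphi_v)\,dg\quad\text{is a multiple of}\quad P(g_x\varphi_v).$$

*Proof.* We first show that $\int_{H_v}\langle h\varphi_v,\varphi_v\rangle\,dh>0$. The integral converges, because the Harish-Chandra function of $G_v$ is integrable on $H_v$. Positivity is clear at the definite places.

At $\mathfrak p$, the group $H_v$ acts simply transitively on the dense open set of invertible $y$. So the unitary completion of $\pi_{\mathfrak p}$ is a space of vector valued $L^2$ functions on $H_v$. The integral is a positive multiple of $\bigl|\int_\Omega a(y)\psi^{\mathbb C}_{\mathfrak p}(\det y)^{-1}dy\bigr|^2$, which is positive.

At $\tau$, the vector $\varphi_v\in\pi'_v$ is fixed by the maximal compact subgroup of $H_v$. For a vector in the minimal $K_\infty$-type of a discrete series, the diagonal matrix coefficient is positive on the noncompact factor of the Cartan decomposition. This follows from Flensted-Jensen's integral formula; see [Su]. Positivity of the integral follows.

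Now choose $f\in C_c^\infty(G_v)$ with $\pi'_v(f)\varphi_v=\varphi_v$. Choose bases $x(Q)$ of $W'_v$ that depend smoothly on their Gram matrix $Q$, for $Q$ in a small open set $\mathcal U$. By Witt's theorem, $(g,Q)\mapsto g^{-1}x(Q)$ identifies $(H_v\backslash G_v)\times\mathcal U$ with an open subset of $V_v^n$. Take a nonzero $b\in C_c^\infty(\mathcal U)$, and put
$$\phi_v(g^{-1}x(Q))=b(Q)\int_{H_v}f(hg)\,dh.$$

For $x=g_xx(Q)$, the integral in the statement unfolds to $b(Q)P(g_x\pi'_v(f)\varphi_v)$, as required. In the same way, $Z_v$ unfolds to a positive multiple of $\int_{H_v}\langle h\pi'_v(f)\varphi_v,\pi'_v(f)\varphi_v\rangle\,dh$, which is positive. ∎

### 4.2 Realization

**Theorem 4.2 (nonzero period).** *If $L(\frac12,\Pi_\psi)\ne0$, then $W$, the bases of §2.2 and $u^{\mathfrak p}$ can be chosen so that $\kappa(\psi)\ne0$.*

*Proof.* The character $\psi$ is trivial at the nonsplit finite places. By the choice of $V$, every finite component of $\pi'$ therefore lifts to $U(n,n)$. By (T2), the data of Lemma 4.1 can be completed outside $\Sigma$ so that $\theta(\phi,\varphi)\ne0$ on $U(n,n)$.

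By weak approximation, this function is nonzero at an element that is trivial at $\Sigma$. After changing $\phi$ outside $\Sigma$, we may assume that it is nonzero at $1$. Its value there is
$$\sum_{x\in G(F)\backslash V^n}\ \int_{U(x^\perp)(\mathbb A)\backslash G(\mathbb A)}\phi(g^{-1}x)\,P_x(g\varphi)\,dg,$$
where $P_x$ is the period over $U(x^\perp)$.

Some $x$ contributes. It spans a totally positive subspace of dimension $n$, and we put $W=x^\perp$. By Lemma 4.1, $P_x$ is nonzero on a vector whose components at $\Sigma$ are $g_v\varphi_v$, where $g_vW_v=W\otimes F_v$. Transport the bases at $\mathfrak p$ and the base point at $\tau$ by these $g_v$. Then Theorem 3.3 applies. ∎

## 5 Selmer groups

At each place above $p$, ordinarity gives a full flag $\mathrm{Fil}_i\subset\rho_\chi$, with $\dim\mathrm{Fil}_i=i$ and decreasing Hodge–Tate weights. Name the places above $\mathfrak p$ as $w_+$ and $w_-$, so that for an edge character $\psi$ the representation $\rho_\psi$ has $n\pm1$ positive weights at $w_\pm$.

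Let $\mathrm{Sel}^{i,j}(\chi)\subset H^1(E,\rho_\chi)$ consist of the classes that come from $\mathrm{Fil}_i$ at $w_+$, from $\mathrm{Fil}_j$ at $w_-$, and from $\mathrm{Fil}_n$ at the other places above $p$.

Let $\chi$ be algebraic, so that $\rho_\chi$ is pure of weight $-1$. Its local cohomology away from $p$ then vanishes, and no graded piece of a flag is $1$ or $\epsilon$. Poitou–Tate duality gives
$$\dim\mathrm{Sel}^{n+1,n}(\chi)=\dim\mathrm{Sel}^{n,n-1}(\chi)+1. \tag{5.1}$$

Let $\mathrm{Sel}(\chi)$ be the group defined by the subspaces $\rho_\chi^+$ of positive Hodge–Tate weights. For $\chi$ of finite order it is $\mathrm{Sel}^{n,n}(\chi)=H^1_f(E,\rho_\chi)$. For an edge character it is $\mathrm{Sel}^{n+1,n-1}(\chi)$.

### 5.1 Central zeros

We use Hida theory for a unitary group in which $p$ splits completely [Hi, EHLS]. At any tame level, the families of ordinary cusp forms make up a finite projective module $\mathcal H$ over the weight algebra, with an action of the tame Hecke algebra. The fibre at an arithmetic weight contains the classical ordinary holomorphic cusp forms of that weight. At sufficiently regular weights it consists of them.

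**Theorem 5.1 (central zeros).** *Assume (A) and (B), and that $\rho$ is absolutely irreducible. If $\chi$ is algebraic and $L(\frac12,\Pi_\chi)=0$, then $\mathrm{Sel}(\chi)\ne0$.*

*Proof.* **Step 1: a holomorphic cusp form.** Descend $\Pi_\chi$ to a representation $\sigma$ of a totally definite unitary group. By (T1), at each place $\sigma$ lifts to one skew-hermitian space of dimension $2n$. If these spaces are incoherent, change one of them, at an inert place $v_0$ where everything is unramified. We obtain a global space $U$. Let $U^+$ be its sum with a hyperbolic plane.

The lift of $\sigma$ to $U$ is zero, by (T2) and the hypothesis. All local lifts to $U^+$ are nonzero: by persistence away from $v_0$, and by the conservation relation at $v_0$, where the parameter of $\sigma$ has trivial monodromy [AG]. Since $L^S(\frac32,\Pi_\chi)\neq0$, (T2) gives a nonzero cuspidal lift to $U^+$.

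Let $\theta$ be an irreducible constituent of this lift. Replacing $\sigma$ by its dual if necessary, the Hecke eigenvalues of $\theta$ are those of
$$\rho_\chi\oplus1\oplus\epsilon.$$
At a finite place $v\ne v_0$, the representation $\theta_v$ is not tempered, and its parameter is $\Pi_{\chi,v}\oplus|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$ [AG, Mi]. At a split place it is the induced representation $\Pi_{\chi,v}\times1_{GL_2}$.

At a real place, let $l_1>\dots>l_q>0>l_{q+1}>\dots>l_{2n}$ be the infinitesimal character of $\Pi_\chi$. Then $U^+$ has signature $(q+1,2n-q+1)$, and $\theta_v$ is a lowest weight module [KV]. The two new entries of its lowest $K$-type are $n$ and $-n$. Adding $\rho_c-\rho_n$ to this $K$-type gives the ordered tuple
$$(l_1,\dots,l_q,-\tfrac12\ ;\ \tfrac12,l_{q+1},\dots,l_{2n}). \tag{5.2}$$
For a holomorphic discrete series the same recipe gives the Harish-Chandra parameter, which is decreasing.

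**Step 2: $\theta$ is ordinary.** At a place above $p$, an exponent of the Jacquet module and the ordered tuple together define locally algebraic characters $\xi_1,\dots,\xi_{2n+2}$. The exponent gives their smooth parts, and the tuple shifted by $\frac12$ gives their Hodge–Tate weights. Hida's normalized operators act through products of these characters. So the eigenvector is ordinary exactly when all the $\xi_i$ take unit values. In regular weight they are then the successive graded pieces of the ordinary flag.

For $GL_2$, the Steinberg representation with the tuple $(\frac12,-\frac12)$ gives $(\epsilon,1)$. The trivial representation has the reversed exponent, so with the tuple $(-\frac12,\frac12)$ it gives $(1,\epsilon)$. The Jacquet module of $\Pi_{\chi,v}\times1_{GL_2}$ contains every shuffle of exponents of the two factors. By (5.2), $\theta$ therefore has an ordinary holomorphic vector whose ordered list of characters is
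$$\bigl(\text{those of }\rho_\chi^+,\quad1,\quad\epsilon,\quad\text{those of }\rho_\chi/\rho_\chi^+\bigr). \tag{5.3}$$
What matters below is that $1$ comes before $\epsilon$.

**Step 3: control of monodromy.** Let $v\nmid p$ be a ramified place other than $v_0$. Let $N_0$ be the monodromy operator of the tempered parameter $\Pi_{\chi,v}\oplus\mathrm{St}_2$. Call a local parameter *large* if its monodromy operator satisfies $\mathrm{rk}\,N^i\ge\mathrm{rk}\,N_0^i$ for all $i$.

By purity, $N_0^i$ has the largest possible rank between any two Frobenius weight spaces. A large parameter with the same semisimplification is therefore pure as well, and so is tempered.

It follows that $\theta_v$ is not a constituent of a representation induced from an essentially square integrable representation with large parameter. Indeed, all constituents of an induced representation have the same semisimplified parameter [Mœ]. The inducing datum would then be tempered, and so would $\theta_v$.

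At a fixed level, these induced representations form finitely many families under unramified twist. Each family is finite over the Bernstein centre. So their common annihilator in the Hecke algebra does not kill $\theta_v$. It therefore contains an element $h_v$ that acts as the identity on the invariants of $\theta_v$. This element kills every tempered representation with large parameter. Put $h=\prod h_v$, scaled to be integral.

**Step 4: a family.** The module $h\mathcal H$ is torsion free over the weight algebra, and the eigensystem of Step 2 lies in its support. So this eigensystem is a point $x$ of an irreducible family of full dimension. A Zariski dense set of points $y$ of the family come from cuspidal representations of very regular weight that are not killed by $h$.

These representations have generic parameters and are tempered. Their Galois representations $\mathbf r_y$ are pure, ordinary and conjugate self-dual, with distinct Hodge–Tate weights. By Step 3, they are not large at any $v\nmid pv_0$. They interpolate to a semisimple representation $\mathbf r$ over a finite extension of the function field, with two properties.

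- At each $v\nmid pv_0$, no specialization of $\mathbf r$ is large. This is because the ranks of the powers of $N$ can only drop under specialization.
- At each place above $p$, we have $\prod_{i=1}^{2n+2}(\mathbf r(g_i)-\xi_i(g_i))=0$ for all $g_i$ in the local group algebra. This holds at the points $y$. The trace of the product against any global element is therefore zero, so the product vanishes in every semisimple specialization.

Let $\mathbf r_1$ be the absolutely irreducible constituent whose specialization at $x$ contains $1$. We claim that it is not a character. If it were, purity would give $\mathbf r_{1,y}$ and $\mathbf r_{1,y}^{-c}\epsilon$ the same Hodge–Tate weights. Both are constituents of $\mathbf r_y$, so they would be equal. This equality fails at $x$.

Choose a curve through $x$ on which $\mathbf r_1$ stays generically irreducible, and pass to a discrete valuation ring centred at $x$. By Ribet's lemma, $\mathbf r_1$ has a lattice whose reduction has $1$ as its only simple quotient. This reduction has a nonsplit quotient
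$$0\to R\to\mathcal E\to1\to0,\qquad R\in\{\rho_\chi,\epsilon\}.$$

**Step 5: the local conditions.** Fix a place above $p$. By the second property and (5.3), $\mathcal E$ has a local subrepresentation $\mathcal E^+$ whose constituents are among $1$ and those of $\rho_\chi^+$. The constituents of $\mathcal E/\mathcal E^+$ are among $\epsilon$ and those of $\rho_\chi/\rho_\chi^+$. These two lists are disjoint, so $\mathcal E^+$ maps onto $1$.

If $R=\rho_\chi$, then $\mathcal E^+\cap R\subset\rho_\chi^+$. So $\mathcal E$ is a nonzero class in $\mathrm{Sel}(\chi)$, as required.

Suppose $R=\epsilon$. Then $\mathcal E^+$ splits $\mathcal E$ at every place above $p$. At a place $v\nmid pv_0$, a nonsplit extension of $1$ by $\epsilon$ has nonzero monodromy. A reduction of $\mathbf r$ is an extension of $\mathcal E$ by $\rho_\chi$, so it would be large. Hence $\mathcal E$ splits at these places too.

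By Kummer theory, $\mathcal E$ is an element of $\mathcal O_E[1/v_0]^\times\otimes\Phi$ that vanishes at all places above $p$. Taking the norm to $\mathbb Q$ and the $p$-adic logarithm shows that its valuation at $v_0$ is zero. By Leopoldt's conjecture it is then zero, which is a contradiction. ∎

### 5.2 Twisting

**Theorem 5.2 (twisting).** *Assume (B) and (C). There is an admissible $\chi_0$ with $\mathrm{Sel}^{n,n-1}(\chi_0)=0$.*

*Proof.* **Step 1: a preliminary twist.** Choose an odd prime $l\nmid p\cdot\#\mu(E)$. Choose a split place $v_1\nmid p$ of norm $1$ modulo $l$ at which $\rho$ is unramified. There is an admissible character $\chi_1$ of $l$-power order that is ramified at $v_1$.

Let $\bar T$ be the reduction of $\rho_{\chi_1}$. The action of inertia at $v_1$ shows that $\bar T^c\simeq\bar T^\vee(1)$ is not isomorphic to $\bar T$.

Let $E'$ be the compositum of $E^{\rm solv}$ and the field cut out by $\bar\rho$. The subgroups of $\mathrm{Gal}(E'/E)$ fixing these two fields are normal and commute. They act through $\bar\rho$ and $\bar\chi_1$ respectively, and neither has invariants. By the Künneth formula and inflation-restriction,
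$$H^1(\mathrm{Gal}(E'/E),\bar T)=0. \tag{5.4}$$

**Step 2: residual Selmer groups.** Adjoin to $\mathcal O$ a root of unity $\zeta$ of order $p^e$, such that $\zeta-1$ divides a uniformizer of a coefficient ring of $\rho_{\chi_1}$. Let $\varpi$ be a uniformizer of $\mathcal O$. Consider characters $\chi=\chi_1\xi$, where $\xi$ is admissible with values in $\langle\zeta\rangle$. The lattices $T_\chi$ all reduce to $\bar T$, and $T_\chi/(\zeta-1)$ is an extension of scalars of the residual representation.

Propagate the local conditions of $\mathrm{Sel}^{n,n-1}(\chi)$ and $\mathrm{Sel}^{n+1,n}(\chi)$ to $\bar T$. We obtain groups $\mathcal S^-(\chi)\subset\mathcal S^+(\chi)\subset H^1(E,\bar T)$. They are dual Selmer groups, and their dimensions differ by one, as in (5.1) [MR1].

If $\mathcal S^-(\chi)=0$, then $\mathrm{Sel}^{n,n-1}(\chi)=0$. So it suffices to lower the dimension of a nonzero $\mathcal S^-(\chi)$.

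**Step 3: an auxiliary place.** Choose independent classes $s_1\in\mathcal S^-(\chi)$ and $s_2\in\mathcal S^+(\chi)$. By (5.4) and $\bar T\not\simeq\bar T^c$, the image of the homomorphism
$$(s_1,s_2,s_1^c,s_2^c):G_{E'}\longrightarrow\bar T^2\oplus(\bar T^c)^2$$
spans the target.

Let $g$ be an element as in (C). For $\gamma\in G_{E'}$, project the four values at $g\gamma$ to the lines $\bar T/(g-1)$ and $\bar T^c/(g-1)$, and take the resulting $2\times2$ determinant. This is a nonzero polynomial of degree $2<p$ in the image of $\gamma$. So it cannot vanish on a spanning additive subgroup, and we fix $\gamma$ at which it is nonzero.

Let $S$ be a finite set of places that contains the places above $p$ and the ramified places, and that generates the class group of $\mathbf T$. By the Chebotarev theorem, there is a split place $v=\mathfrak q\bar{\mathfrak q}$ outside $S$ whose Frobenius approximates $g\gamma$. Then

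- localization maps $\langle s_1,s_2\rangle$ isomorphically onto $H^1_{\rm ur}(E_{\mathfrak q},\bar T)\oplus H^1_{\rm ur}(E_{\bar{\mathfrak q}},\bar T)$;
- $\mathfrak q$ splits in the solvable extension generated by the $p^e$-th roots of the $S$-units of $E$.

By the second property, there is an admissible character $\xi'$ of order $p^e$ that is trivial at $S$, totally ramified at $v$, and unramified elsewhere.

**Step 4: the dimension drops.** The local conditions for $\chi\xi'$ differ from those for $\chi$ only at $\mathfrak q$ and $\bar{\mathfrak q}$. We check that at these places the new condition contains no nonzero unramified class.

Put $A=T_{\chi\xi'}\otimes\mathbb Q_p/\mathbb Z_p$. The new condition at $\mathfrak q$ is the image of $H^0(E_{\mathfrak q},A)/\varpi$. The class of an element $\varpi y$ is unramified only if $(\zeta-1)y=0$. But $H^0(E_{\mathfrak q},A)$ is a direct summand of $A[\zeta-1]$, by Step 2. So in that case $\varpi y\in\varpi H^0(E_{\mathfrak q},A)$, and the class is zero. The same argument works at $\bar{\mathfrak q}$.

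By the first property and global duality, removing the conditions at $\mathfrak q$ and $\bar{\mathfrak q}$ does not enlarge $\mathcal S^-(\chi)$. Hence $\mathcal S^-(\chi\xi')\subset\mathcal S^-(\chi)$. Its classes are therefore unramified at $\mathfrak q$ and $\bar{\mathfrak q}$, and so are zero there. In particular, it does not contain $s_1$. ∎

## 6 Nontriviality, examples and further questions

### 6.1 Proof of the main theorem

Theorem 1.1 follows from Theorem 5.2 and the next result.

**Theorem 6.1 (criterion).** *Assume (A) and (B), and that $\rho$ is absolutely irreducible. The conclusions of Theorem 1.1 hold for every admissible $\chi_0$ with $\mathrm{Sel}^{n,n-1}(\chi_0)=0$.*

*Proof.* At algebraic characters, $\mathrm{Sel}^{i,j}(\chi)$ is the first cohomology group of the fibre at $\chi$ of a perfect complex over the principal ideal domain $\Lambda$, namely Nekovář's Selmer complex [Ne]. Its dimension is therefore at least a generic value, with equality for all but finitely many $\chi$.

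By hypothesis, the generic dimension of $\mathrm{Sel}^{n,n-1}$ is zero. By (5.1), that of $\mathrm{Sel}^{n+1,n}$ is one. By (2.1) and Theorem 5.1, the intermediate group $\mathrm{Sel}^{n,n}(\chi)$ is nonzero for every $\chi$ of finite order. Its generic dimension is therefore one. This proves part 2.

For all but finitely many edge characters $\psi$, we now have $\mathrm{Sel}^{n,n-1}(\psi)=0$ and $\mathrm{Sel}^{n+1,n}(\psi)=\mathrm{Sel}^{n,n}(\psi)$. Hence
$$\mathrm{Sel}(\psi)=\mathrm{Sel}^{n+1,n-1}(\psi)=\mathrm{Sel}^{n,n-1}(\psi)=0.$$
Theorem 5.1 then gives $L(\frac12,\Pi_\psi)\ne0$.

The decomposition group at $w$ is open in $\Gamma$. So we can choose such a $\psi$ that also satisfies $H^0(E_w,\mathsf V\otimes\underline\psi)=0$. By Theorem 4.2, there is a choice of $W$ and $u$ with $\kappa(\psi)\neq0$.

The vanishing of $H^0$ shows that the Iwasawa cohomology module has no torsion supported at $\psi$. So $\kappa$ is not a torsion element. The fibre of this module at any $\chi$ injects into $H^1(E_w,\mathsf V\otimes\underline\chi)$. Therefore $\kappa(\chi)\ne0$ for all but finitely many $\chi$. Part 1 follows from (2.3). ∎

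### 6.2 Symmetric powers

Let $A/\mathbb Q$ be an elliptic curve with a prime of multiplicative reduction, and let $F$ be real quadratic. Choose $E$ so that one multiplicative place of $F$ is inert and all other bad places split. For every $n$, the representation
$$\rho=(\mathrm{Sym}^{2n-1}V_pA)(1-n)$$
comes from a cuspidal $\Pi$ [NT].

The root number is $(-1)^{n[F:\mathbb Q]}(-1)^{2n-1}=-1$, so (A) holds. Let $p>\max(2n,3)$ be a good ordinary prime that splits completely in $E$, and suppose that the image of $G_E$ on $A[p]$ contains $SL_2(\mathbb F_p)$. Then (B) holds. The group $SL_2(\mathbb F_p)$ is perfect, it acts irreducibly on $\mathrm{Sym}^{2n-1}$, and its nontrivial unipotent elements have one-dimensional fixed spaces. So (C) holds.

By Serre's theorems, Theorem 1.1 therefore applies to a density one subset of the primes that split completely in $E$.

### 6.3 Remarks and further questions

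- Kottwitz's description of the cohomology identifies $\mathsf V\otimes\underline\chi$ with $\rho_\chi$ or its conjugate. We have not used this. Granting it, the two parts of Theorem 1.1 say that the Selmer group is spanned by a special cycle.
- One can take $\chi_0=1$ if $H^1_f(E,\rho)$ is a line with nonzero image in $H^1(E_{w_-},\mathrm{Fil}_n/\mathrm{Fil}_{n-1})$. We do not prove that the twist can always be omitted.
- The proof produces $W$ and does not allow us to prescribe it. It also gives no information on the further average over $U(W')$ that is taken in [GS].
- The case $F=\mathbb Q$, the orthogonal pair of [Co2, Zh] and the Gan–Gross–Prasad pair are not covered.
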